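# Finite-time singularities in two-dimensional magnetohydrodynamics without resistivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two blow-up theorems for planar incompressible MHD. The ideal system develops a singularity from smooth data under arbitrarily small forces that remain smooth in space and time up to the singular time. The viscous non-resistive system develops a singularity with no force at all, starting from a fluid at rest and an arbitrarily small Hölder continuous magnetic field in a local well-posedness class.

## 1. Introduction

The two-dimensional generalized MHD system is

$$
\begin{aligned}
\partial_tu+u\cdot\nabla u+\nabla p+\nu(-\Delta)^\alpha u&=b\cdot\nabla b+f,\\
\partial_tb+u\cdot\nabla b+\kappa(-\Delta)^\beta b&=b\cdot\nabla u+g,\qquad \operatorname{div}u=\operatorname{div}b=0 .
\end{aligned}\tag{1}
$$

For $b=g=0$ it is globally regular. The basic question is whether the magnetic coupling can destroy this regularity.

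**Known results.** Following Wu [20], Tran, Yu and Zhai [19] proved global regularity in several ranges of exponents, including $\kappa=0$, $\alpha\ge2$. With resistivity, regularity is now known for $\nu=0$, $\beta>1$ [6, 14] and for $\alpha>0$, $\beta=1$ [12], with logarithmic refinements [10]. Without resistivity, the condition $\alpha\ge2$ has to my knowledge been weakened only logarithmically.

The two physical non-resistive cases are the *ideal* system ($\nu=\kappa=0$) and the *viscous* system ($\nu=\alpha=1$, $\kappa=0$). Both have global solutions for small localized perturbations of a uniform field [5, 17]. The viscous system has unique local solutions in $H^s$, $s>1$ [13], and for $(u_0,b_0)\in\dot B^{2/q-1}_{q,1}\times\dot B^{2/q}_{q,1}$, $1\le q\le4$ [16].

Negative results include norm inflation in borderline spaces [4] and blow-up in one-dimensional models [9]. In three dimensions the Euler singularities of [18, 3] solve ideal MHD with $b=0$, but this reduction gives nothing in the plane. I know of no earlier finite-time singularity, forced or unforced, for finite-energy solutions of either planar system in a well-posedness class.

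**Theorem A (ideal MHD, smooth data and forces).** *Let $\nu=\kappa=0$, $k\in\mathbb N$ and $\varepsilon>0$. There exist $T\in(0,1)$, divergence-free mean-zero forces $f,g\in C^\infty([0,T]\times\mathbb T^2)$ with $\|(f,g)\|_{C^k}\le\varepsilon$, and a solution $(u,b)\in C^\infty([0,T)\times\mathbb T^2)$ of (1) such that*

$$
|u|+|b-e_1|\le\varepsilon,\qquad \limsup_{t\uparrow T}\big(\|\nabla u(t)\|_\infty+\|\nabla b(t)\|_\infty\big)=\infty .
$$

*Initially $b=e_1$ and $u$ is a single Fourier mode.*

Call a distributional solution on $[0,T]\times\mathbb R^2$ *regular* if $u\in L^\infty_tL^2\cap L^2_tH^1$, $\nabla u\in L^1_tL^\infty$ and $b\in L^\infty_{t,x}$.

**Theorem B (viscous MHD, no force).** *Let $\nu=\alpha=1$, $\kappa=0$ and $f=g=0$. There exist $h>0$ and a compactly supported divergence-free field*

$$
b^*\in C^h(\mathbb R^2)\cap B^{1/2+h}_{4,1}(\mathbb R^2)\cap C^\infty(\mathbb R^2\setminus\{0\})
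$$

*with the following property. For every sufficiently small $\varepsilon>0$ there is a time $T_\varepsilon\asymp\varepsilon^{-2}$ such that the data $(0,\varepsilon b^*)$ have a unique regular solution on each $[0,T']$ with $T'<T_\varepsilon$. This solution satisfies $b\in L^\infty(0,T';C^h)$ and*

$$
\|b(t)\|_\infty\asymp(T_\varepsilon-t)^{-1/2}.
$$

The data in Theorem B are subcritical and belong to the class of [16]. The proof also gives $C_c^\infty$ data, uniformly small in $C^h$, for which $\|b\|_\infty$ becomes arbitrarily large within a fixed time.

**What is not proved.** Theorem A uses forces in both equations. The field $b^*$ is not smooth at the origin and is not in $H^1$. The unforced problems with $C^\infty$ data are not settled here, nor is the case $\nu=0$, $\beta=1$.

**Ideas and credit.** Theorem A uses the layer-by-layer strategy of Córdoba and Martínez-Zoroa [7], with high-order corrections and slowly increasing smoothness as in [1, 2, 3]. The new part is the mechanism. A standing Alfvén wave alternately stretches and compresses field lines. A much thinner wave, with fronts along those lines, is very sensitive to their direction. By tilting the lines minutely, we let it exchange energy with the standing wave only at favorable instants, so that it grows exponentially. A final tilt turns it into a faster standing wave, and the process repeats.

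Theorem B sums the hyperbolic strains of many scales, as in [15, 11, 8]. Its new building block is a tall stack of flat magnetic eddies. The strain compresses the stack until the tensions of its eddies add up. The stack then increases the strain on all smaller stacks.

Sections 2 and 3 are independent and have separate notation.

## 2. Proof of Theorem A

### 2.1. Amplifiers and the iteration

Let $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{F,G\}=\nabla^\perp F\cdot\nabla G$. We consider smooth pairs $(\psi,a)$ such that $\psi$ and $a+x_2$ are $2\pi$-periodic. Put

$$
u=\nabla^\perp\psi,\quad b=\nabla^\perp a,\quad D=\partial_t+u\cdot\nabla,\quad B=b\cdot\nabla,
$$
$$
R_1=D\Delta\psi-B\Delta a,\qquad R_2=Da,\qquad c^\pm=-(D\pm B)\log|b| .
$$

Every such pair solves ideal MHD with $f=\nabla^\perp\Delta^{-1}R_1$ and $g=\nabla^\perp R_2$. All $C^j$ norms include time derivatives.

A *window* consists of an interval $I=[t_0,t_0+\tau]$ and a point $x_0$. Write $\mathbb B_\rho$ for the disc with center $x_0$ and radius $\rho\tau$.

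**Definition.** Let $\epsilon=(\log\Lambda)^{-10}$. A pair defined for $0\le t\le t_0+\tau$ is a *$(\Lambda,J)$-amplifier* in this window if $\Lambda^{-1}\le\tau\le10^{-3}$ and the following hold.

* **(A1)** $\|(\psi,a+x_2)\|_{C^J(I\times\mathbb T^2)}\le\Lambda$.
* **(A2)** $\|R_2\|_{C^J(I\times\mathbb B_{100})}\le\Lambda^{-J}$.
* **(A3)** There are numbers $r\in[\frac12,2]$ and $\epsilon^{-2}\tau^{-1}\le\gamma\le\Omega\le\Lambda$, and smooth functions $\varphi^\pm$ on $I\times\mathbb B_{100}$, such that $\varphi^+-\varphi^--2\Omega t$ is constant, $10/\tau\le|\partial_2\varphi^\pm|\le|\nabla\varphi^\pm|\le\Lambda$, and

$$
|(D\mp B)\varphi^\pm|\le\epsilon/\tau,\qquad |r^{\mp1}c^\pm-\gamma\cos\varphi^\pm|\le\epsilon\gamma .\tag{2}
$$

**Proposition 1.** *For each $K\ge2$ there is $J(K)$ such that, for every $J'$, the following holds when $\Lambda\ge\Lambda_*(K,J')$. Let $(\psi,a)$ be a $(\Lambda,J(K))$-amplifier with $|u|+|b-e_1|\le1/20$. Then there is a $(\Lambda',J')$-amplifier $(\psi',a')$, with $\Lambda'\ge\Lambda^2$ and $I'\subset[t_0+\tau/5,\,t_0+9\tau/10]$, which equals $(\psi,a)$ for $t\le t_0+\tau/10$. On its whole domain,*

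$$
\|(R_1',R_2')-(R_1,R_2)\|_{C^K}+\|u'-u\|_\infty+\|b'-b\|_\infty\le\Lambda^{-1}.\tag{3}
$$

**Proof of Theorem A from Proposition 1.** We may assume that $J(K)$ is increasing and $\varepsilon\le1/20$. Let $K_0=k+2$. For a large integer $\Omega$, put $s=\Omega^{-1/2}$, $\vartheta=\Omega(x_1-x_2)$ and

$$
\psi=\tfrac s\Omega\cos\vartheta\cos\Omega t,\qquad a=-x_2-\tfrac s\Omega\sin\vartheta\sin\Omega t .
$$

This standing wave has $R_1=R_2=0$ and $c^\pm=s\Omega\cos(\vartheta\pm\Omega t)(1+O(s))$. With $\varphi^\pm=\vartheta\pm\Omega t$, it is a $(\Lambda_0,J(K_0))$-amplifier on $[0,10^{-3}]$, where $\Lambda_0=\Omega^{J(K_0)}$.

Apply the proposition repeatedly, with $K=K_n$ and $J'=J(K_n+1)$. Set $K_{n+1}=K_n+1$ if $\Lambda_{n+1}\ge\Lambda_*(K_n+1,J(K_n+2))$, and $K_{n+1}=K_n$ otherwise. Since $\Lambda_{n+1}\ge\Lambda_n^2$, we have $K_n\to\infty$. Moreover $\sum\Lambda_n^{-1}\le2/\Lambda_0$, which gives all the smallness assertions.

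The windows shrink to a time $T$, and their left endpoints $t_n$ increase strictly to $T$. The pairs stabilize on compact subsets of $[0,T)$. By (3), their residuals converge in every $C^K([0,T]\times\mathbb T^2)$.

Finally, (A3) provides a point at time $t_n$ where $|c^+|\ge\gamma_n/4$, and $\gamma_n\to\infty$. The induction equation gives $|c^+|\le C(|\nabla u|+|\nabla b|+|g|)$, so the gradients are unbounded. ∎

We now prove Proposition 1. Multiplicative constants may depend on $K$ and $J'$. Constants in exponents depend only on $K$. All are uniform over amplifiers.

### 2.2. Oscillatory profiles

For $\lambda\in\mathbb N$ and a function $F(t,x,\theta)$ that is $2\pi$-periodic in $\theta$, put $F^\sharp=F(t,x,\lambda a(t,x))$. Let $\langle F\rangle$ be the $\theta$-mean and $\tilde F=F-\langle F\rangle$. Let $\partial_\theta^{-1}F$ be the mean-zero primitive of $\tilde F$. The chain rule gives

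$$
\Delta F^\sharp=\lambda^2(\mathcal PF)^\sharp,\qquad \{F^\sharp,G^\sharp\}=\lambda[F,G]^\sharp,\qquad DF^\sharp=(DF+\lambda R_2F_\theta)^\sharp,
$$

where

$$
\mathcal P=|b|^2\partial_\theta^2+\lambda^{-1}(2\nabla a\cdot\nabla+\Delta a)\partial_\theta+\lambda^{-2}\Delta,\qquad
[F,G]=F_\theta BG-G_\theta BF+\lambda^{-1}\{F,G\}.
$$

For $W=(\psi,a,\Psi,A)$ with $\langle\Psi\rangle=0$, define

$$
E=D\mathcal P\Psi-B\mathcal PA+[\Psi,\mathcal P\Psi+\lambda^{-1}\Delta\psi]-[A,\mathcal PA+\lambda^{-1}\Delta a],
$$
$$
\mathcal E_1=R_1+\lambda\langle E\rangle,\quad \mathcal E_2=R_2,\quad \mathcal E_3=\partial_\theta^{-2}E,\quad \mathcal E_4=DA-B\Psi+[\Psi,A].
$$

The pair $(\psi',a')=(\psi+\lambda^{-1}\Psi^\sharp,\ a+\lambda^{-1}A^\sharp)$ then has the exact residuals

$$
R_1'=\mathcal E_1+\lambda(\partial_\theta^2\mathcal E_3)^\sharp+\lambda^2\mathcal E_2(\mathcal P\Psi_\theta)^\sharp,\qquad
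R_2'=\mathcal E_2+\lambda^{-1}\mathcal E_4^\sharp+\mathcal E_2A_\theta^\sharp .\tag{4}
$$

Integration by parts in $\theta$ gives

$$
\begin{gathered}
\mathcal E_1=R_1\big(\psi,a+\lambda^{-1}\langle A\rangle\big)+Q(\Psi)-Q(\tilde A),\\
Q(F)=\lambda B\langle F_\theta\mathcal PF\rangle+\langle\{F,\mathcal PF\}\rangle .
\end{gathered}\tag{5}
$$

Since $\langle F_\theta F_{\theta\theta}\rangle=0$, no $\mathcal E_i$ contains a positive power of $\lambda$. Also, $\mathcal E_1$ has zero spatial mean.

We tilt the field by adding a function $\Xi(t,x)$ to $A$. Apart from terms with a factor $\lambda^{-1}$, this adds

$$
(B\Xi)|b|^2A_\theta\ \text{ to }\mathcal E_3,\qquad D\Xi+(B\Xi)\Psi_\theta\ \text{ to }\mathcal E_4 .\tag{6}
$$

### 2.3. Smoothing, coordinates and parameters

We first arrange that the field is exactly frozen in and that all derivatives are controlled. Mollify $(\psi,a)$ in $(t,x)$ at scale $\Lambda^{-J}$, for $t_0+\tau/10\le t\le t_0+9\tau/10$. The change is $O(\Lambda^{1-J})$ in $C^{J-1}$. Hence the new $R_2$ is $O(\Lambda^{2-J})$ in $C^{J-2}$ on $\mathbb B_{100}$.

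Since $b$ is close to $e_1$, its field lines are graphs and $(t,x_1,a)$ are coordinates. On $\mathbb B_{45}$, solve $B\psi_c=R_2$ by integrating along field lines from the vertical line through $x_0$. Multiply $\psi_c$ by a cutoff equal to $1$ on $\mathbb B_{40}$, and add the result to $\psi$. This makes $R_2=0$ on $\mathbb B_{40}$.

The correction is $O(\Lambda^{C(K)-J})$ in $C^{K+3}$. The exponent $C(K)$ is independent of $J\ge K+6$, because the estimate uses only derivatives controlled by (A1).

Interpolate between the original and corrected pairs during $[t_0+\tau/10,t_0+\tau/5]$. Fix $J=J(K)$ so large that the total change is at most $\Lambda^{-10}$ in $C^{K+3}$. We keep the name $(\psi,a)$. Its residuals have changed by $O(\Lambda^{-9})$ in $C^K$, and (2) holds with $2\epsilon$ in place of $\epsilon$. On $I_1=[t_0+\tau/5,t_0+9\tau/10]$ we have

$$
R_2=0\ \text{ in }\mathbb B_{40},\qquad \|(\psi,a+x_2)\|_{C^j}\le C_j\Lambda^{C(j+1)}\quad\text{for all }j .
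$$

In the coordinates $(t,x_1,a)$, the induction equation gives $\partial_t(1/b_1)+\partial_1(u_1/b_1)=0$. Thus the form $(dx_1-u_1\,dt)/b_1$ is closed on each level surface of $a$. Integrating it, we obtain a function $\sigma$ on $I_1\times\mathbb B_{12}$ with

$$
D\sigma=0,\qquad B\sigma=1 .
$$

In the coordinates $(t,\sigma,a)$ we therefore have $D=\partial_t$ and $B=\partial_\sigma$. The coordinate change and its inverse obey bounds of the same form $C_j\Lambda^{C(j+1)}$. Fix a cutoff $\zeta(x)$ equal to $1$ on $\mathbb B_9$ and supported in $\mathbb B_{10}$.

Choose parameters in the order

$$
\Lambda\lll N\lll\omega_0\lll s^{-1}\lll\delta^{-1}\lll\lambda .
$$

Each is, within a factor $2$, a sufficiently large power of its predecessor, with exponent depending only on $K$. In particular, $N$ is chosen so that the coefficients below formed from $\psi,a,\sigma$ and the cutoffs are bounded by $N$, with $j$-th derivatives bounded by $C_jN^j$ for $j\ge1$.

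Call a function *negligible* if its $C^P$ norm is $O(\lambda^{-P})$. The integer $P=P(K,J')$ is chosen at the end.

### 2.4. Amplification

By (A3), the times at which $\varphi^+-\varphi^-\in2\pi\mathbb Z$ form a progression with step $\pi/\Omega$. Call them *pulse times*, and let $d(t)$ be $\Omega$ times the distance from $t$ to this progression. Choose smooth $\pi/\Omega$-periodic functions $\chi,\chi_1$ with values in $[0,1]$ such that

* $\chi=1$ for $d\le\epsilon-\epsilon^2$, and $\chi=0$ for $d\ge\epsilon$;
* $\chi_1=0$ for $d\le\epsilon-2\epsilon^2$, and $\chi_1=1$ for $d\ge\epsilon-\epsilon^2$.

Their $j$-th derivatives can be taken to be $O(\Lambda^{2j})$. Put $\omega=\omega_0\chi_1$, adjusting $\omega_0$ so that the integral of $\omega$ over a period lies in $2\pi\mathbb Z$.

Each period contributes at most $2\epsilon$ to $\gamma\int\chi$, while $\gamma\int_{I_1}\chi\ge c\epsilon\gamma\tau\ge c/\epsilon$. So there are pulse times $t_1<t_*$ in the middle half of $I_1$ such that, with $G(t)=\gamma\int_{t_1}^t\chi$,

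$$
G_*:=G(t_*)\in[\log^2\Lambda,\ \log^2\Lambda+1].
$$

We work on $I_*=[t_1-\frac\epsilon{2\Omega},\,t_*+\frac\epsilon{2\Omega}]$ with the weight $w(t)=se^{G(t)-G_*}\le2s$. For a weight $v$, write $F=\mathcal O(v)$ if

$$
|D^i\partial_{\sigma,a}^j\partial_\theta^lF|\le C_{ijl}\,v\,\omega_0^iN^j\quad\text{for all }i,j,l .
$$

Call a profile *admissible* if it has zero $\theta$-mean and is supported where $|x-x_0|\le6\tau+2(t-\inf I_*)$. Its spatial support then lies in $\mathbb B_8$. For $Y=(Y^+,Y^-)$, define

$$
L^\pm=D\mp B\mp\omega\partial_\theta,\qquad (\mathcal LY)^\pm=L^\pm Y^\pm-\chi c^\pm Y^\mp .
$$

**Lemma 2.** *(a) If $F=\mathcal O(w)$ is admissible, then the solution $Y=\mathcal L^{-1}F$ with zero data at $\inf I_*$ is admissible and is $\mathcal O(w)$.*

*(b) There are an admissible solution $Y_0=\mathcal O(w)$ of $\mathcal LY_0=0$ and a point $x_*\in\mathbb B_1$ such that*

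$$
Y_0^\pm(t_*,x_*,\theta)=\rho^\pm\cos(\theta+\vartheta^\pm),\qquad \rho^\pm=s\,r^{\pm1/2}\big(1+O(\log^{-6}\Lambda)\big).
$$

*Proof.* (a) The characteristics have spatial speed less than $2$, which gives the support statement. Put $n(t)=\max_\pm r^{\mp1/2}\sup|Y^\pm(t)|$. Integration along characteristics and (2) give

$$
n(t)\le\int_{\inf I_*}^t\big((1+2\epsilon)G'n+2\sup|F|\big).
$$

Since $\epsilon G_*\le1$, Gronwall's inequality yields $n\le Cw$.

The derivatives $\partial_\sigma,\partial_a,\partial_\theta$ commute with $L^\pm$. Their commutators with $\chi c^\pm$ involve only lower derivatives of $Y$, so induction gives their bounds. The bounds on $D$-derivatives then follow from the equation.

(b) Let $\Theta=\int_{t_1}^t\omega$ and $Y_0^\pm=se^{-G_*}r^{\pm1/2}\operatorname{Re}(y^\pm e^{i(\theta\pm\Theta)})$. The equation becomes

$$
(D\mp B)y^\pm=\chi r^{\mp1}c^\pm e^{\mp2i\Theta}y^\mp .\tag{7}
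$$

At $t_1$, let both $y^\pm$ equal a cutoff that is $1$ on $\mathbb B_4$ and is supported in $\mathbb B_5$. As in (a), $Y_0$ is admissible and is $\mathcal O(w)$.

In the cone $t\ge t_1$, $|x-x_0|\le4\tau-2(t-t_1)$, compare $y^\pm$ with $\bar y^\pm=\exp(G\cos\varphi^\pm)$, which has the same data. On $\operatorname{supp}\chi$ we have $|\bar y^+-\bar y^-|\le2\epsilon Ge^G$. Also $e^{i\Theta}=1$ there, except on a set $S$ occupying a fraction $2\epsilon$ of each pulse. By (2), the error of $\bar y$ in (7) is at most

$$
Ce^G\big(\epsilon(1+G)G'+\mathbf 1_SG'+\epsilon G/\tau\big).
$$

The expression in parentheses has time integral $O(\epsilon G_*^2)=O(\log^{-6}\Lambda)$. The Gronwall estimate in (a) therefore gives $|y^\pm-\bar y^\pm|\le Ce^G\log^{-6}\Lambda$ in the cone.

By (A3) there is $x_*\in\mathbb B_1$ with $\cos\varphi^+(t_*,x_*)=1$. Since $t_*$ is a pulse time, also $\cos\varphi^-(t_*,x_*)=1$. Thus $\bar y^\pm(t_*,x_*)=e^{G_*}$. ∎

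We now solve the nonlinear oscillatory equations to high order. Take

$$
A=\Xi+\tilde A,\qquad \Xi=-\omega\zeta\sigma,\qquad Z^\pm=|b|(\Psi\pm\tilde A),
$$

with $Z$ admissible. On $\mathbb B_9$ we have $B\Xi=-\omega$. By (6), the principal parts of $\mathcal E_3$ and $\tilde{\mathcal E}_4$ are

$$
D(|b|^2\Psi)-(B+\omega\partial_\theta)(|b|^2\tilde A)\quad\text{and}\quad D\tilde A-(B+\omega\partial_\theta)\Psi .
$$

Hence

$$
|b|^{-1}\mathcal E_3\pm|b|\tilde{\mathcal E}_4=L^\pm Z^\pm-c^\pm Z^\mp+\mathcal N^\pm(Z).\tag{8}
$$

Here $\mathcal N$ consists of linear terms carrying a factor $\lambda^{-1}$, and quadratic terms containing neither $\omega$ nor time derivatives. All have bounded differential order.

Between pulses, the large frequency $\omega_0$ removes the coupling. To see this, put $Z=Y+\mathcal QY$, where

$$
(\mathcal QY)^\pm=\mp\frac{(1-\chi)c^\pm}{2\omega_0}\,\partial_\theta^{-1}Y^\mp .
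$$

Use $L^\pm=L^\mp\mp2B\mp2\omega\partial_\theta$ and the fact that $\omega=\omega_0$ on $\operatorname{supp}(1-\chi)$. This gives

$$
L^\pm Z^\pm-c^\pm Z^\mp=\big(\mathcal LY+\mathcal Q\mathcal LY+\omega_0^{-1}\mathcal N_0Y\big)^\pm,
$$

where $\mathcal N_0$ is linear, has coefficients $\mathcal O(N^C)$, and takes no time derivative of $Y$.

Let $\eta_0(t)$ be a cutoff that vanishes near $\inf I_*$ and equals $1$ for $t\ge t_1$. With $Y=\eta_0Y_0+\mathcal L^{-1}F$, expression (8) becomes $\eta_0'Y_0+F+\mathcal S(F)$, where

$$
\mathcal S(F)=\mathcal Q\mathcal LY+\omega_0^{-1}\mathcal N_0Y+\mathcal N(Z).
$$

By Lemma 2, each term of $\mathcal S$ gains one of the factors $N^C/\omega_0$, $\omega_0^C/\lambda$ or $sN^C$. All three are at most $1/N$. Thus, for admissible $F,\hat F=\mathcal O(w)$ with $F-\hat F=\mathcal O(\mu w)$,

$$
\mathcal S(F)=\mathcal O(w/N),\qquad \mathcal S(F)-\mathcal S(\hat F)=\mathcal O(\mu w/N).
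$$

Set $F_0=0$ and $F_{i+1}=-\mathcal S(F_i)$. Then $F_i+\mathcal S(F_i)=\mathcal O(N^{-i-1}w)$. We stop after a fixed number of steps, depending on $P$ and $K$, when this is negligible. The term $\eta_0'Y_0$ is also negligible, because $w\le e^{-\log^2\Lambda}$ on its support.

Call the result $W_0=(\psi_0,a_0,\Psi_0,A_0)$, where $(\psi_0,a_0)$ is the smoothed pair. The profiles and $\Xi$ vanish near $\inf I_*$, and we extend them by zero to earlier times. We have shown that $\mathcal E_3(W_0)$ and $\tilde{\mathcal E}_4(W_0)$ are negligible, that $Z=\mathcal O(s)$, and that

$$
Z^\pm(t_*,x_*,\theta)=\rho^\pm\cos(\theta+\vartheta^\pm)+O(s/N)\quad\text{in }C^2_\theta .\tag{9}
$$

By (5) and the choice of parameters,

$$
\|\mathcal E_1(W_0)-R_1(\psi_0,a_0)\|_{C^K}\le\omega_0^C(s^2+\lambda^{-1})\le\Lambda^{-2}.\tag{10}
$$

### 2.5. Making the new wave oscillate

Put $M=s^{-2}$, $\tau'=\delta^2$ and $\Omega'=M/\tau'$. Use the fast time $\xi=(t-t_*)/\tau'\in[0,2]$. On this interval $\Xi=0$. Fix a cutoff $\eta(\xi)$ equal to $0$ for $\xi\le\frac12$ and to $1$ for $\xi\ge1$. The second tilt is

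$$
\Xi'=-\Omega'\eta\zeta\sigma .
$$

The mean stress will now oscillate rapidly in time, so we must also correct the mean fields. We seek

$$
W=(\psi_0+\delta\psi_1,\ a_0+\delta a_1,\ \Psi_0+\Psi_1,\ \Xi'+A_0+A_1).
$$

Let $H=D_0\Xi'-\eta\langle\mathcal E_4(W_0)\rangle$, where $D_0$ is the material derivative of $\psi_0$. We want the following four expressions to be small:

$$
\begin{gathered}
\delta\Delta^{-1}\big(\mathcal E_1(W)-\mathcal E_1(W_0)\big),\qquad \delta\big(\mathcal E_2(W)-\mathcal E_2(W_0)\big),\\
\delta^2|\nabla a_0|^{-2}\big(\mathcal E_3(W)-\mathcal E_3(W_0)\big),\qquad \delta^2\big(\mathcal E_4(W)-\mathcal E_4(W_0)-H\big).
\end{gathered}
$$

Write $F=\mathcal O'(v)$ if $|\partial_{\xi,x}^j\partial_\theta^lF|\le C_{jl}vM^j$ for all $j,l$. Let $V=(\psi_1,a_1,\Psi_1,A_1)$, with $\langle\Psi_1\rangle=0$ and with $\Psi_1,\tilde A_1$ supported in $\mathbb B_8$. By (5), (6) and $\delta^2\partial_t=\partial_\xi$, the four expressions equal

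$$
\mathcal L'V-M\eta\,(0,0,\partial_\theta A_0,\partial_\theta\Psi_0)+\delta\mathcal N'(V),\tag{11}
$$

where

$$
\mathcal L'V=\big(\partial_\xi\psi_1,\ \partial_\xi a_1,\ \partial_\xi\Psi_1-M\eta\partial_\theta A_1,\ \partial_\xi A_1-M\eta\partial_\theta\Psi_1\big).
$$

The remainder $\mathcal N'$ is a polynomial expression of bounded degree and differential order, which also involves $\Delta^{-1}$, $\partial_\theta^{-1}$ and $\langle\cdot\rangle$. Its coefficients are $\mathcal O'(M^C)$. Indeed, $H$ cancels $D_0\Xi'$, and after multiplication by the prefactors, $\Xi'$ enters only through $\delta^2\Xi'$ and $\lambda^{-1}\Xi'$. Both are $\mathcal O'(M^C)$.

With zero data, $\mathcal L'$ is inverted by integration in $\xi$ and translation in $\theta$. This inverse preserves the classes $\mathcal O'(v)$, as do the three operators just listed. Define

$$
V_0=(\mathcal L')^{-1}\big[M\eta(0,0,\partial_\theta A_0,\partial_\theta\Psi_0)\big],\qquad
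V_{i+1}=V_0-\delta(\mathcal L')^{-1}\mathcal N'(V_i).
$$

The iterates are $\mathcal O'(M^C)$, and each step reduces (11) by a factor $\delta M^C\le\delta^{1/2}$. They vanish for $\xi\le\frac12$. They retain the support condition, because the third and fourth equations are local in $x$ and every oscillating term has an oscillating factor.

After finitely many steps we obtain $W$ such that, up to negligible errors,

$$
\mathcal E_i(W)=\mathcal E_i(W_0)\quad(i=1,2,3),\qquad \mathcal E_4(W)=\mathcal E_4(W_0)+H .\tag{12}
$$

For $t\le t_*$ set $W=W_0$ and $H=0$. Write $W=(\psi,a,\Psi,A)$ from now on. Adding and subtracting the last two components of (11) gives, with $\Theta'=M\int_0^\xi\eta$,

$$
\Psi\pm(A-\Xi')=(\Psi_0\pm A_0)(t_*,x,\theta\pm\Theta')+\mathcal O'(\delta M^C).\tag{13}
$$

### 2.6. The result is a new amplifier

Let $(\psi',a')$ be the pair associated with $W$ in §2.2. Its window is $I'=[t_*+\tau',t_*+2\tau']$, with center $x_*$. Put $\Lambda'=\lambda^{2J'+2}$. The chain rule gives (A1).

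**Proof of (3) and (A2).** On the support of the oscillating profiles, $\mathcal E_2(W)$ is negligible. Take $P$ large enough that all negligible terms contribute $o((\Lambda')^{-J'})$ to (4) in $C^{\max(K,J')}$. By (12), the remaining changes of the residuals from those of $(\psi_0,a_0)$ are the quantity in (10) and

$$
\lambda^{-1}\big(\langle\mathcal E_4(W_0)\rangle+H\big).
$$

This function does not depend on $\theta$, so its $C^K$ norm is at most $\lambda^{-1}\delta^{-C}\le\Lambda^{-2}$. It vanishes in the new window, where $\eta=\zeta=1$ and $D_0\sigma=0$. This proves (A2) and the residual part of (3).

For the remaining part of (3), note that

$$
u'=u+(\Psi_\theta b+\lambda^{-1}\nabla^\perp\Psi)^\sharp,\qquad b'=\big((1+A_\theta)b+\lambda^{-1}\nabla^\perp A\big)^\sharp .
$$

By $Z=\mathcal O(s)$ and (13), these differ from the fields of $(\psi_0,a_0)$ by $O(s)$.

**Proof of (A3).** For any profile $F$,

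$$
(D'\pm B')F^\sharp=\big((D\pm B)F+\lambda\mathcal E_2F_\theta+[\Psi\pm A,F]\big)^\sharp .
$$

In the new window, $B\Xi'=-\Omega'(1+O(\delta M^C))$. If $|\nabla_{x,\theta}F|\le M^C$, it follows that

$$
\tau'(D'\pm B')F^\sharp=\big((\partial_\xi\pm M\partial_\theta)F\big)^\sharp+O(\delta M^C).\tag{14}
$$

This local computation does not require periodicity in $\theta$. Define

$$
\varphi'^{\,\pm}=\lambda a\pm\Theta'+\vartheta^\pm .
$$

These phases have the required difference and gradient bounds. By (14), $\tau'|(D'\mp B')\varphi'^{\,\pm}|\le C\delta M^C$.

Next apply (14) to $F=\log|(1+A_\theta)b+\lambda^{-1}\nabla^\perp A|$. Put $b_*=|\nabla a_0(t_*,x_*)|$. Since $|x-x_*|\le100\delta^2$, equations (13) and (9) give

$$
\tau'c'^{\,\pm}=-\left(\frac{(\partial_\xi\pm M\partial_\theta)A_\theta}{1+A_\theta}\right)^{\!\sharp}+O(\delta M^C)
=\frac M{b_*}\big(\rho^\pm\cos\varphi'^{\,\pm}+O(s/N)\big).
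$$

Take $r'=(\rho^+/\rho^-)^{1/2}$ and $\gamma'=\Omega'(\rho^+\rho^-)^{1/2}/b_*$. Then $r'=r^{1/2}(1+o(1))\in[\frac12,2]$, $\gamma'\le\Omega'\le\Lambda'$, and $\gamma'\tau'\asymp s^{-1}$.

The new tolerance $\epsilon'=(\log\Lambda')^{-10}$ is comparable to $(\log\Lambda)^{-10}$. The quantities $1/N$, $s$ and $\delta M^C$ are bounded by negative powers of $\Lambda$. Hence (A3) holds for large $\Lambda$. This proves Proposition 1 and Theorem A. ∎

## 3. Proof of Theorem B

We choose a large constant $L\ge100$, then a small $h\le1/L$, and finally a small $\varepsilon$. Unless stated otherwise, $c$ and $C$ are absolute and $C_L$ depends only on $L$.

### 3.1. The data

For $n\ge0$ put

$$
\ell_n=e^{-10n},\qquad G_n=he^{hn},\qquad v_n^0=L(1-hn),
$$
$$
w_n=\ell_ne^{v_n^0},\qquad H_n=\ell_ne^{-v_n^0},\qquad A_n=G_n^{1/2}e^{v_n^0}.
$$

Fix a nonzero $\chi\in C_c^\infty((1,2))$ and define

$$
b_n^0=\nabla^\perp\Big[e^{-2L}w_nA_n\,\chi\big(\tfrac{|y_1|}{w_n}\big)\chi\big(\tfrac{|y_2|}{H_n}\big)\sin\big(\tfrac{e^{2L}|y_2|}{w_n}\big)\Big],\qquad b^*=\sum_{n\ge0}b_n^0 .
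$$

The supports are disjoint, have area at most $4\ell_n^2$, and accumulate only at $0$. Since $e^{2L}H_n/w_n=e^{2Lhn}\ge1$, direct differentiation gives

$$
\begin{gathered}
|b^0_{n,1}|\le CA_n,\qquad |b^0_{n,2}|\le Ce^{-2L}A_n,\qquad \int|b^0_{n,1}|^2\ge cA_n^2\ell_n^2,\\
|b_n^0\cdot\nabla b_n^0|\le CA_n^2/w_n,\qquad |\nabla b_n^0|\le C_LA_n/w_n .
\end{gathered}\tag{15}
$$

By interpolation, the $C^h$ and $B^{1/2+h}_{4,1}$ norms of $b_n^0$ are at most $C_LA_nw_n^{-h}$ and $C_LA_n\ell_n^{1/2}w_n^{-1/2-h}$, respectively. Both sequences decay geometrically because $L\ge100$. So $b^*$ has the stated regularity.

Write the physical solution as $(\varepsilon^2u,\varepsilon b)(\varepsilon^2t,x)$. The system becomes

$$
\varepsilon^2(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p=b\cdot\nabla b,\qquad \partial_tb+u\cdot\nabla b=b\cdot\nabla u .\tag{16}
$$

We first solve it with the smooth data $(0,\sum_{n\le N}b_n^0)$, where $N>1/h$.

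The smooth solution continues as long as $\int\|\nabla u\|_\infty dt$ is finite. Indeed, this integral bounds $\|b\|_\infty$, and the usual viscous $H^m$ estimate has growth rate $C_{m,\varepsilon}(\|\nabla u\|_\infty+\|b\|_\infty^2)$.

By uniqueness, $u(Px)=Pu(x)$ and $b(Px)=-Pb(x)$ for both coordinate reflections $P$. In particular, $u_i=0$ on $\{x_i=0\}$.

Let $X$ be the flow of $u$. Then $b=\sum b_n$, where $b_n\circ X=(\nabla X)b_n^0$. The supports $\Sigma_n(t)$ of the $b_n$ remain disjoint. Put $F_n=b_n\cdot\nabla b_n$, and let $U_n=E*F_n$ be the steady Stokes velocity, where

$$
E_{ij}(x)=\frac1{4\pi}\Big(-\delta_{ij}\log|x|+\frac{x_ix_j}{|x|^2}\Big).
$$

By symmetry, $\nabla U_n(t,0)=\operatorname{diag}(g_n,-g_n)$. Define

$$
S_n=\sum_{m<n}g_m,\qquad V_n=\int_0^tS_n,\qquad v_n=v_n^0+V_n,\qquad \mu_n=G_ne^{v_n}.
$$

Thus $S_n$ is the strain that the larger stacks exert on stack $n$.

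### 3.2. The cascade

Put $W=L+V_N$, $\Gamma=e^{W/L}$ and $z_n=W-Lhn$. Then

$$
z_n(0)=v_n^0,\qquad z_N=v_N,\qquad G_n=h\Gamma e^{-z_n/L}.
$$

**Lemma 3.** *Suppose that on a time interval starting at $0$ we have $v_N\le0$ and, for all $n\le N$,*

$$
|g_n|\le C_0G_n\min(1,e^{4v_n}),\qquad g_n\ge c_0G_n\ \text{ whenever }v_n\ge2 .\tag{17}
$$

*If $L$ is large in terms of $c_0$ and $C_0$, then on this interval*

$$
S_n\ge0,\qquad c\Gamma\le\dot W\le C\Gamma,\qquad |\min(v_n,4)-\min(z_n,4)|\le1,\qquad v_n\le CL,\tag{18}
$$
$$
\int\mu_n\,dt\le C_Lh,\qquad \sum_n\mu_n\le C_L\Gamma .\tag{19}
$$

*Here the constants may also depend on $c_0$ and $C_0$.*

*Proof.* We argue by continuity, assuming the third inequality of (18) and $\Gamma\ge2$. Both hold strictly at time $0$. If $z_n\le5$, summing a geometric series gives

$$
\sum_{m\ge n}|g_m|\le Ch\Gamma\sum_{m\ge n}e^{3z_m}\le\frac CL\,\Gamma e^{3z_n}.\tag{20}
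$$

Let $n_*\le N$ be the first index with $z_{n_*}<3$. For $m<n_*$ we have $v_m\ge2$, and hence $g_m\ge c_0G_m$. Moreover,

$$
\sum_{m<n_*}G_m=h\,\frac{e^{hn_*}-1}{e^h-1}\in[\Gamma/5,\Gamma].
$$

For large $L$, these positive terms dominate the sum (20) with $n=n_*$. Hence all $S_n\ge0$ and $\dot W=S_N\asymp\Gamma$. In particular $\Gamma\ge e$, and every $v_n$ and $z_n$ is nondecreasing.

As long as $z_n\le5$, estimate (20) and $\Gamma\,dt\le C\,dz_n$ give

$$
|v_n-z_n|\le\frac CL\int_{-\infty}^5e^{3z}\,dz\le\frac12 .
$$

Once $z_n\ge5$, monotonicity gives $v_n\ge4$. This closes the continuity argument.

Next, $S_n\le C_0e^{hn}=C_0\Gamma e^{-z_n/L}$, so $dv_n/dz_n\le Ce^{-z_n/L}$. Up to the first time at which $z_n\ge0$, we have $v_n\le L$. Integrating from that time gives $v_n\le CL$. Therefore

$$
\mu_n\le C_Lh\,\Gamma e^{-z_n/L}\min(1,e^{z_n}).
$$

Integrating this with $\Gamma\,dt\le C\,dz_n$, and summing it over $n$, gives (19). ∎

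Since $-\frac d{dt}\Gamma^{-1}\asymp1/L$, the interval in the lemma has length at most $CL$.

### 3.3. Control of the full solution

As long as $v_N\le0$, we propagate the following bounds for all $n$ and all $y\in\Sigma_n(0)$:

1. $X_1/(e^{V_n}y_1)$ and $X_2/(e^{-V_n}y_2)$ lie in $[\frac12,2]$.
2. $|e^{-V_n}b_n(t,X)-b^0_{n,1}e_1|\le\eta A_n$.
3. $\|F_n\|_4\le C_1\mu_n\ell_n^{-1/2}$.
4. $|v_{n+1}-v_n|\le1$.

Here $\eta$ is a small absolute constant and $C_1$ is a large one. By (15), the bounds hold initially with room to spare. Assume that they hold on some interval.

**The sign of the strain.** Put $d_n=\ell_ne^{|v_n|}$. Bounds 1, 2 and 4 give

$$
\Sigma_n\subset\{d_n/2\le|x|\le6d_n\},\qquad d_{n+1}\le e^{-9}d_n,\qquad \|b_n\|_\infty^2\asymp G_ne^{2v_n}.
$$

We have $g_n=\int\partial_1\partial_kE_{1j}\,b_{n,j}b_{n,k}$. In polar coordinates, $\partial_1^2E_{11}=\cos4\vartheta/(4\pi|x|^2)$. Thus

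$$
g_n=\int\frac{\cos4\vartheta\;b_{n,1}^2+O(|b_{n,2}||b_n|)}{4\pi|x|^2}\,dx .
$$

Since $|\Sigma_n|\le4\ell_n^2$, this gives $|g_n|\le CG_ne^{2v_n-2|v_n|}$.

If $v_n\ge2$, then $|x_2/x_1|\le8e^{-4}$ on $\Sigma_n$, so $\cos4\vartheta\ge\frac12$ there. Bound 2 and (15) now give $g_n\ge(c-C\eta)G_n$. Hence (17) holds with absolute constants, and Lemma 3 applies. In particular, $\|b_n\|_\infty^2\le C_L\mu_n$ and $\mu_n\le C_LG_n$.

**Inertia.** In this step constants may depend on $L$ and $h$, but not on $N$ or $\varepsilon$. Put $U=\sum U_n$, $r=u-U$ and $\sigma=b\otimes b$. The preceding bounds give $\|\sigma\|_{L^1\cap L^4}\le C$, and therefore $\|U\|_\infty+\|\nabla U\|_4\le C$.

Let $\mathbb P$ be the Leray projection. Then

$$
r(t)=-e^{t\Delta/\varepsilon^2}U(0)-\int_0^te^{(t-t')\Delta/\varepsilon^2}\Phi(t')\,dt',\qquad \Phi=\partial_tU+\mathbb P(u\cdot\nabla u).
$$

The stress satisfies $\partial_t\sigma=-\operatorname{div}(u\sigma)+\nabla u\,\sigma+\sigma\nabla u^{\mathsf T}$. The Calderón–Zygmund and Hardy–Littlewood–Sobolev inequalities give

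$$
\|\partial_tU\|_4\le C\|u\sigma\|_4+C\||\nabla u||\sigma|\|_{4/3}.
$$

Hence $\|\Phi\|_4\le C(1+\rho)^2$, where $\rho(t)=\sup_{[0,t]}(\|r\|_\infty+\|\nabla r\|_4)$. Heat kernel estimates give $\rho\le C+C\varepsilon^{1/2}(1+\rho)^2$. For small $\varepsilon$, continuity therefore bounds $\rho$ and $\|\Phi\|_4$.

The first term in the formula for $r$ contributes $O((\varepsilon^2/t)^{1/4})$ to $\|\nabla r\|_\infty$ and $O((\varepsilon^2/t)^{1/2})$ to $\|\nabla^2r\|_4$. The second contributes $O(\varepsilon^{3/2})$ to $\|\nabla r\|_\infty$. By maximal regularity for the heat equation, it contributes $O(\varepsilon^2)$ to $\|\nabla^2r\|_{L^4_{t,x}}$. Therefore

$$
\big\|\,\|\nabla r\|_\infty+\|\nabla^2r\|_4\,\big\|_{L^{3/2}_t}\le C\varepsilon^{1/2}\le h .\tag{21}
$$

**The flow on one stack.** Set

$$
\mathsf e_n=\sum_me^{-|n-m|}\mu_m+\|\nabla r\|_\infty+\|\nabla^2r\|_4 .
$$

By (19) and (21), $\int\mathsf e_n\,dt\le C_Lh$. We claim that on $\Sigma_n$,

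$$
\begin{gathered}
|\nabla u-\operatorname{diag}(S_n,-S_n)|+\Big|\frac{u_1}{x_1}-S_n\Big|+\Big|\frac{u_2}{x_2}+S_n\Big|\le C_L\mathsf e_n,\\
\|\nabla^2u\|_{L^4(\Sigma_n)}\le C_L\mathsf e_n\ell_n^{-1/2}.
\end{gathered}\tag{22}
$$

For the stack's own velocity, bound 3 gives

$$
\|\nabla U_n\|_\infty\le C\|F_n\|_4|\Sigma_n|^{1/4}\le C\mu_n,\qquad \|\nabla^2U_n\|_4\le C\mu_n\ell_n^{-1/2}.
$$

For the other stacks we use

$$
|\nabla^jU_m(x)|\le C_L\mu_md_m^2\operatorname{dist}(x,\Sigma_m)^{-j-1},\qquad j=0,1,2 .
$$

If $m<n$, this gives $|\nabla U_m(x)-\nabla U_m(0)|\le C_L\mu_md_n/d_m$ for $|x|\le6d_n$. If $m>n$, it gives $|\nabla U_m|+|U_m|/|x|\le C_L\mu_m(d_m/d_n)^2$ for $|x|\ge d_n/4$. In both cases $|\nabla^2U_m|\le C_L\mu_me^{-|n-m|}/\ell_n$ on $\Sigma_n$.

To estimate the quotients in (22), integrate the $i$-th component of each summand of $u$ from the axis $x_i=0$, where it vanishes. The one exception is $m>n$ with $|x_i|\ge|x|/2$, where we use the bound on $|U_m|/|x|$ directly. This proves (22).

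**Closing the bounds.** By (22), the ratios in bound 1 are $\exp(O(C_Lh))$.

The vector $\zeta=e^{-V_n}b_n(t,X)$ satisfies

$$
\dot\zeta=-2S_n\zeta_2e_2+O(C_L\mathsf e_nA_n).
$$

Since $S_n\ge0$, the left side of bound 2 is at most $(Ce^{-2L}+C_Lh)A_n$.

The material derivative commutes with $b_n\cdot\nabla$, so

$$
(\partial_t+u\cdot\nabla)F_n=F_n\cdot\nabla u+\nabla^2u(b_n,b_n).
$$

Together with $\dot\mu_n=S_n\mu_n$ and (22), this gives

$$
\frac d{dt}\frac{\ell_n^{1/2}\|F_n\|_4}{\mu_n}\le C_L\mathsf e_n .
$$

Finally, $|v_{n+1}-v_n|\le Lh+\int|g_n|\,dt\le C_Lh$. With $L$ large and then $h$ small, all four bounds improve strictly.

We also have $\|\nabla u\|_\infty\le C_L\Gamma+\|\nabla r\|_\infty$. Hence the smooth solution exists, and all the estimates hold, until the time $T_N$ at which $v_N=0$, that is, $\Gamma=e^{hN}$. With constants depending only on $L$ and $h$,

$$
T_N\asymp1,\qquad \Gamma(t)^{-1}-e^{-hN}\asymp T_N-t,\qquad \|b(t)\|_\infty^2\asymp\Gamma(t).\tag{23}
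$$

The last relation follows from (18). For its lower bound, use an index with $z_n\in[0,1]$. This already proves the statement about smooth data made after Theorem B.

### 3.4. The limit

Pass to a subsequence with $T_N\to T\asymp1$, and fix $T'<T$. On $[0,T']$, $\Gamma$ is bounded uniformly for large $N$. So (18) gives $\mu_n\le C_{T'}e^{-(L-1)hn}$. For $q=2/(1-h)>2$, bound 3 yields

$$
\|b\cdot\nabla b\|_q\le C\sum_n\mu_n\ell_n^{-h}\le C_{T'} .
$$

With (21), it follows that $\nabla^2u$ is bounded in $L^{3/2}_t(L^q+L^4)$ and $\nabla u$ is bounded in $L^{3/2}_tC^h$. The formula $b\circ X=(\nabla X)b(0)$ then bounds $b$ in $L^\infty_tC^h$, with uniformly bounded support.

These bounds, the energy identity and the equations give a subsequence along which $b$ converges uniformly and $u$ converges in $L^2_{\rm loc}$, for each $T'<T$. The limit is a regular solution of (16) with data $(0,b^*)$, and it retains all these bounds. By (23),

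$$
\|b(t)\|_\infty^2\asymp(T-t)^{-1}.
$$

Undoing the scaling gives the stated rate, with $T_\varepsilon=T/\varepsilon^2$.

### 3.5. Uniqueness

Let $(\bar u,\bar b)$ be another regular solution on $[0,T']$ with the same data, and let $\bar X$ be its flow. The Lipschitz stream function of $\bar b$ is transported by $\bar u$, up to a function of time. Hence $\bar b\circ\bar X=(\nabla\bar X)b^*$.

Put $w=\bar u-u$ and $Y=\bar X\circ X^{-1}=\mathrm{id}+\xi$. The map $Y$ is bi-Lipschitz and preserves area, and $\xi\in L^\infty_tH^1$. Moreover,

$$
\bar b\circ Y=b+b\cdot\nabla\xi,\qquad (\partial_t+u\cdot\nabla)\xi=w\circ Y+(u\circ Y-u).
$$

Let $\mathcal M$ be the Hardy–Littlewood maximal operator. We use the standard inequality

$$
|\phi(x)-\phi(y)|\le C|x-y|\big(\mathcal M\nabla\phi(x)+\mathcal M\nabla\phi(y)\big).
$$

With the Sobolev embedding, it gives $\|\phi\circ Y-\phi\|_{q_0}\le C\|\nabla\phi\|_{q_1}\|\xi\|_{H^1}$ whenever $q_1>1$ and $0<1/q_0-1/q_1\le\frac12$.

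Differentiate the equation for $\xi$ and apply this estimate to $\nabla u$, using $\nabla^2u\in L^1_t(L^q+L^4)$. We obtain

$$
\frac d{dt}\|\xi\|_{H^1}\le C\|w\|_{H^1}+m(t)\|\xi\|_{H^1},\qquad m\in L^1(0,T').
$$

A change of variables and an integration by parts give

$$
\int(\bar b\otimes\bar b-b\otimes b):\nabla w
=\int(b\cdot\nabla\xi)\cdot(b\cdot\nabla)(w\circ Y)-\int(b\cdot\nabla b)\cdot(w\circ Y-w).
$$

Since $b\in L^\infty$ and $b\cdot\nabla b\in L^q$ with $q>2$, the right side is bounded by $C\|\xi\|_{H^1}\|\nabla w\|_2$. The energy estimate for $w$ therefore reads

$$
\frac{\varepsilon^2}2\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2\le\varepsilon^2\|\nabla u\|_\infty\|w\|_2^2+C\|\xi\|_{H^1}\|\nabla w\|_2 .
$$

Gronwall's inequality applied to $\varepsilon^2\|w\|_2^2+\|\xi\|_{H^1}^2$ gives $w=\xi=0$. This completes the proof of Theorem B. ∎
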